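\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\dist}{\texttt{dist}}
\newcommand{\pos}{\texttt{pos}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stronger Additive Spanner Lower Bounds\\ by an Obstacle Product with Overlapping Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $+k$ \emph{additive spanner} of a graph is a subgraph in which no distance grows by more than $k$. We study how large $k$ must be when the spanner has linear size, and obtain the following:
\begin{itemize}
\item There are $n$-node graphs on which every spanner with $O(n)$ edges has additive error $\widetilde{\Omega}(n^{7/30})$. The previous bounds were $\Omega(n^{1/7})$, by Bodwin and Hoppenworth [FOCS '22], and $\Omega(n^{3/17})$, by Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu [ICALP '24].
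\item Every graph is known to have a linear-size \emph{emulator} with error $O(n^{0.191})$. Since $7/30>0.233$, it follows that linear-size spanners need polynomially more error than linear-size emulators.
\end{itemize}
Our graphs are obstacle products in which two critical paths may travel together through polynomially many inner graphs. This permits a much smaller outer graph. The inner graphs are arranged so that the longer two paths stay together, the more it costs to switch from one to the other.
\end{abstract}

\section{Introduction}

Spanners are sparse subgraphs that can stand in for a graph in distance computations. At least $n-1$ edges are needed to keep an $n$-node graph connected, so spanners with $O(n)$ edges are the sparsest one can ask for. If error is measured multiplicatively, the best guarantee at this size is $\Theta(\log n)$ \cite{ADDJS93}. The additive version of the question is still open. All input graphs in this paper are undirected and unweighted.

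\begin{definition}[Additive Spanners]
A spanning subgraph $H$ of $G$ is a $+k$ additive spanner if $\dist_H(s,s')\le \dist_G(s,s')+k$ for all nodes $s,s'$. The least such $k$ is the additive error of $H$.
\end{definition}

Constant error is possible with $O(n^{4/3})$ edges \cite{BKMP10}, but Abboud and Bodwin \cite{AB17} showed that polynomially sparser spanners must have polynomial error. For $O(n)$ edges, the problem is therefore to find the right exponent. The upper bound has dropped from $\widetilde O(n^{9/16})$ \cite{Pettie09} through $O(n^{3/7+\eps})$ \cite{BV16} to $O(n^{0.403})$ \cite{TZ23}. The lower bound has risen from $\Omega(n^{1/22})$ \cite{AB17} through $\Omega(n^{1/11})$ \cite{HP18,Lu19} and $\Omega(n^{2/21})$ \cite{LVWX22} to the $\Omega(n^{1/7})$ of Bodwin and Hoppenworth \cite{BH22}. The best lower bound known to us is $\Omega(n^{3/17})$, due to Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu \cite{BHVWX24}.

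\subsection{New Lower Bounds}

We raise the exponent from $3/17\approx 0.176$ to $7/30\approx 0.233$.

\begin{theorem}[Main Result]\label{thm:main}
For every sufficiently large $n$ and every $1\le c\le n^{1/400}$, there is an $n$-node graph on which every spanner with at most $cn$ edges has additive error
\[
\Omega\left(\frac{n^{7/30}}{c^{8}\log^{16}n}\right).
\]
\end{theorem}

The new exponent crosses a threshold that the earlier ones did not. A $+k$ \emph{emulator} of $G$ is a weighted graph $H$ on the same nodes, not necessarily a subgraph, with $\dist_G\le \dist_H\le \dist_G+k$. Hoppenworth \cite{Hop24} proved that, for each fixed $\eps>0$, every graph has an emulator with $O(n)$ edges and error $O(n^{1/(3+\sqrt5)+\eps})$. As $1/(3+\sqrt5)<0.191$, we get:

\begin{corollary}[Spanners versus Emulators]
The worst-case additive error of $O(n)$-size spanners exceeds that of $O(n)$-size emulators by a factor of $\Omega(n^{0.04})$.
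\end{corollary}

The proof of Theorem \ref{thm:main} is self-contained. It does not close the gap to the upper bound; see Section \ref{sec:future}.

\section{Technical Overview and Comparison to Prior Work}

This section is informal and ignores logarithmic factors. The proofs do not depend on it.

\subsection{The Obstacle Product Framework}

The obstacle product \cite{AB17} starts from an \emph{outer graph} carrying a family of \emph{critical paths}. Outer nodes are replaced by \emph{inner graphs}, and outer edges are replaced by long paths. Error $k$ is forced by three requirements.
\begin{enumerate}
\item A path that does not follow the sequence of inner graphs of a critical path is longer by at least $k$.
\item A critical path crosses $k$ inner graphs, and it loses at least $+1$ in each one where the spanner drops one of its edges.
\item The inner graphs are dense and hold a good fraction of all nodes, so a sparse spanner must drop many of their edges.
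\end{enumerate}
A dense inner graph crossed by $q$ paths has at most about $q^2$ nodes \cite{CE06}. By the third requirement, this is also the budget for the long paths attached to it.

\subsection{Improvements in Prior Work}

Earlier improvements came from using unlayered graphs \cite{BH22}, and from refining the \emph{alternation product} of Hesse \cite{Hesse03}, which lets several critical paths share an outer edge \cite{AB17,LVWX22,BHVWX24}. In all of these constructions, two critical paths have at most one outer edge in common. The $q$ paths through an inner graph must then scatter at once, and the outer graph must be wide enough to hold them.

\begin{center}
\begin{tabular}{|llll|}
\hline
Lower Bound & Outer Edges Common to Two Paths & Alternation? & Citation\\
\hline
$\Omega(n^{1/22})$ & at most one & Yes & \cite{AB17}\\
$\Omega(n^{1/11})$ & none & No & \cite{HP18,Lu19}\\
$\Omega(n^{2/21})$ & at most one & Yes & \cite{LVWX22}\\
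$\Omega(n^{1/7})$ & none & No & \cite{BH22}\\
$\Omega(n^{3/17})$ & at most one & Yes & \cite{BHVWX24}\\
$\widetilde\Omega(n^{7/30})$ & polynomially many & No & this paper\\
\hline
\end{tabular}
\end{center}

\subsection{Improvements in Our Work: Overlapping Paths}

\paragraph{Separating paths slowly.} Each critical path carries a binary word. At a step whose index is divisible by $2^r$, it moves sideways by the number formed by about the first $r$ bits of its word. The average step is then small, and so the outer graph is narrow. In exchange, two paths whose words first differ at bit $r$ stay together for about $2^r$ steps, and a spanner might use one in place of the other. We prevent this by placing them about $2^r$ apart in the inner graph, using the bit-reversal order. Long overlaps between critical paths appear in the hopset lower bound of Bodwin and Hoppenworth \cite{BH23}; here the inner graph has to pay for them.

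\paragraph{Cheap penalties in the outer graph.} Convex edge lengths make the critical paths shortest, but one wrong step costs only about $k/q$. We record the total length modulo $q$ in an extra coordinate, so that a path which ends in the right place pays a multiple of $k$. This is a cyclic version of the quadratic coordinate in the convex sets of \cite{VXX24,BHVWX24}. Large steps need very long edges, and we merge these into binary trees, in the spirit of the Steiner shallow-light trees of Elkin and Solomon \cite{ES15}.

\paragraph{Sharing the long edges.} If every path had its own edge of length $k$, the budget would force $q\ge k$. We instead let $m^2$ paths share an edge. The ports of an inner graph have positions in a two-dimensional box, and paths that share a port have different \emph{velocities} $v\in\{0,\dots,m-1\}^2$. Crossing an inner graph shifts the position by $2v$, at a cost quadratic in $v$. Whenever an outer step reveals a bit of $v$, we subtract the drift caused by that bit, which keeps the positions inside the box. Revealing $r$ bits splits a shared edge $2^r$ ways, but this is needed only once in $2^r$ steps.

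\paragraph{The count.} We take $q=m^5$ and $k=m^7$. The outer graph has $k$ layers, $km$ sideways positions, and $q$ values of the cyclic coordinate. Each of its nodes becomes $q^2$ nodes, so $n=k\cdot km\cdot q\cdot q^2=m^{30}$.

\medskip
We take two tools from \cite{BH22}: a Coppersmith--Elkin grid with nearly parallel edge vectors as the core of the inner graph, and the analysis of a path by moves and a potential function.

\subsection{Future Directions}\label{sec:future}

The natural goal is the exact exponent, and we do not reach it: it now lies between $7/30$ and $0.403$. We have no evidence that $7/30$ is optimal. Our analysis extracts at most $+1$ from each inner graph, and a cyclic coordinate of size $q$ is a large price for the first requirement above. A saving in either place would be of interest.

\section{Construction Framework}

We write $[N]=\{0,\dots,N-1\}$, and $\nu(t)$ for the largest $r$ with $2^r\mid t$, where $\nu(0)=\infty$. Logarithms are binary and hidden constants are absolute. A connection ``of length $r$'' is a path of $r$ edges with new internal nodes, so the final graph is unweighted.

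\paragraph{Parameters.} Fix powers of two $m=2^h$ and $C$ with $64\le h^2\le C$ and $C^{12}\le m$. Set
\begin{gather*}
A=C^4,\qquad \kappa=\frac1{16A^2},\qquad \lambda_1=\kappa m,\qquad \lambda_2=\kappa m^2,\qquad W_1=4hm,\qquad W_2=4hm^2,\\
Q=8m^2W_1W_2=128h^2m^5,\qquad \Lambda=\frac{2Q}{AC}=\frac{256h^2m^5}{C^5},\qquad D=\frac{4\Lambda}{C^2},\qquad L=m^7,\\
B=5h+\log C,\qquad Z=2^B=Cm^5,\qquad \mu=96\kappa hm^2,\qquad K=\mu BZ,\qquad R=20ChmL.
\end{gather*}
All of these except $\kappa$ are integers, and direct substitution gives
\begin{equation}\label{eq:scales}
2m(\lambda_1W_1+\lambda_2W_2)\le D/10,\qquad 7D\le\Lambda,\qquad 16\Lambda\le \mu m^5\le K.
\end{equation}
For $P,P'\in\zz^2$ we use the weighted notation
\[
\ip{P}{P'}=\lambda_1P_1P_1'+\lambda_2P_2P_2',\qquad \|P\|^2=\ip PP,\qquad \|P\|_1=\lambda_1|P_1|+\lambda_2|P_2|.
\]
We call $[W_1]\times[W_2]$ \emph{the box}. By \eqref{eq:scales}, if $v\in[m]^2$ and $P$ is a point of the box or a difference of two such points, then
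\begin{equation}\label{eq:small}
|2\ip vP|\le D/10.
\end{equation}

\subsection{Labels and Ports}

The graph will have \emph{layers} $t\in[L]$ and \emph{gaps} $t\in\{0,\dots,L\}$. Layer $t$ lies between gaps $t$ and $t+1$.

\paragraph{Labels.} A \emph{label} is a tuple
\[
\ell=(i,v_1,y_1,v_2,y_2)\in[C]\times[m]\times[m]\times[m]\times[m^2].
\]
We call $i$ its \emph{class} and $v=(v_1,v_2)$ its \emph{velocity}. Its \emph{word} $a(\ell)\in[Z]$ is the $B$-bit number obtained by writing $i,v_1,y_1,v_2$ in binary, each with its most significant bit first, and then writing $y_2$ with its \emph{least} significant bit first. Labels and words are in bijection. We number the bits of a word from $0$ at the right end. Thus $y_2$ occupies bits $0,\dots,2h-1$, then $v_2$ occupies bits $2h,\dots,3h-1$, and the class occupies the bits from $5h$ on.

\paragraph{Prefixes.} For a gap $t$, let $\nu_t=\min\{\nu(t),4h\}$ and
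\[
b_t=\begin{cases}\log C+\nu_t&\text{if }\nu_t<h,\\ \log C+h+\nu_t&\text{if }\nu_t\ge h.\end{cases}
\]
The \emph{prefix} of $\ell$ at gap $t$ is the number $d_t(\ell)\in[2^{b_t}]$ formed by the first $b_t$ bits of $a(\ell)$. A prefix always determines the class. At most $L/2^r$ of the gaps $1,\dots,L$ have $\nu_t=r$, so
\begin{equation}\label{eq:levels}
\sum_{t=1}^{L}2^{\nu_t}\le 5hL.
\end{equation}

\paragraph{Positions.} Let $v_j^{(r)}$ be the $r$th most significant of the $h$ bits of $v_j$. The \emph{position} $Y_t(\ell)\in\zz^2$ of $\ell$ at gap $t$ has coordinates
\[
Y_{t,1}(\ell)=y_1+2\sum_{r=1}^h v_1^{(r)}2^{h-r}\,(t\bmod 2^r),\qquad
Y_{t,2}(\ell)=y_2+2\sum_{r=1}^h v_2^{(r)}2^{h-r}\,(t\bmod m2^r).
\]
For fixed $t$, a label is determined by its class, velocity, and position. A \emph{$t$-port} is a pair of the form $(d_t(\ell),Y_t(\ell))$.

\begin{lemma}[Properties of Labels]\label{lem:labels}~
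\begin{enumerate}
\item The points $Y_t(\ell)$, $Y_t(\ell)+v$, and $Y_t(\ell)+2v$ lie in the box.
\item For each $t\ge1$ there is a function $f_t$ such that $Y_{t-1}(\ell)+2v=Y_t(\ell)+f_t(d_t(\ell))$ for all $\ell$.
\item Let $(d,Y)$ and $(d,Y')$ be $t$-ports with the same prefix. If $m\mid t$, then $Y_1=Y_1'$. If $m^22^r\mid t$ with $0\le r\le 2h$, then $Y_2\equiv Y_2'\pmod{2^r}$. If $m^4\mid t$, then $Y_2=Y_2'$.
\end{enumerate}
\end{lemma}
\begin{proof}~
\begin{enumerate}
\item The coordinates are nonnegative and are less than $(2h+3)m$ and $(2h+3)m^2$, respectively.
\item The vector $Y_{t-1}(\ell)+2v-Y_t(\ell)$ equals
\[
\Big(2m\sum_{r\le h:\ 2^r\mid t}v_1^{(r)},\ \ 2m^2\sum_{r\le h:\ m2^r\mid t}v_2^{(r)}\Big).
\]
Every bit in these sums belongs to the prefix $d_t(\ell)$.
\item If $m\mid t$, then $Y_{t,1}(\ell)=y_1$ and the prefix contains $y_1$. If $m^22^r\mid t$, then $Y_{t,2}(\ell)=y_2$ and the prefix contains the $r$ least significant bits of $y_2$. For $r=2h$ these are all of its bits.\qedhere
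\end{enumerate}
\end{proof}

\subsection{Base Graph $G_B$}

The nodes of $G_B$ are the points of $[A(\Lambda+1)]\times[2C\Lambda]$. Two nodes are adjacent if they differ by one of the vectors $\vec g_i=(A-i^2,\,i)$ with $i\in[C]$. For $p\in[Q]$, let
\[
o_p=\big(p\bmod (A/2),\ \lfloor 2p/A\rfloor\big).
\]
The \emph{track} $(i,p)$ is the path $o_p,\ o_p+\vec g_i,\ \dots,\ o_p+\Lambda\vec g_i$. It stays in $G_B$, because $2p/A<C\Lambda$. Finally, define
\[
\phi_i(x,y)=\frac{x+2iy}{A+i^2},\qquad \sigma_i(p)=\lfloor\phi_i(o_p)\rfloor.
\]
We have $0\le\sigma_i(p)\le \tfrac12+2C^2\Lambda/A\le D$.

\begin{lemma}[Properties of Base Graph $G_B$]\label{lem:base}
The graph $G_B$ has at most $8Q\Lambda$ nodes, and for all $i\in[C]$ and $p,p'\in[Q]$:
\begin{enumerate}
\item The tracks are pairwise edge-disjoint, and each is the unique shortest path between its ends.
\item $\dist(o_p,\,o_{p'}+\Lambda\vec g_i)\ge\Lambda-D$.
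\item $\sigma_i(p)+\dist(o_p,\,o_{p'}+\Lambda\vec g_i)-\sigma_i(p')\ge\Lambda+\max\left\{0,\ \frac{|p-p'|}{2A^2}-2\right\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number of nodes is $2AC\Lambda(\Lambda+1)=4Q(\Lambda+1)$. For all $i,j\in[C]$ we have
\begin{equation}\label{eq:convex}
\phi_i(\vec g_j)=1-\frac{(i-j)^2}{A+i^2}\in(0,1].
\end{equation}
\begin{enumerate}
\item Tracks with different $i$ use different edge vectors. Tracks with the same $i$ are node-disjoint, since the first coordinates of $o_p$ and $o_{p'}$ differ by less than $A/2\le A-i^2$. By \eqref{eq:convex}, a step raises $\phi_i$ by at most $1$, with equality only for the step $+\vec g_i$. This proves uniqueness.
\item The first coordinate must increase by at least $\Lambda(A-C^2)-A/2$, and a step increases it by at most $A$. So at least $\Lambda-\Lambda/C^2-1/2\ge\Lambda-D$ steps are needed.
\item Let $\psi_i(x,y)=y-ix/(A-i^2)$. Then
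\[
|\psi_i(\vec g_j)|=|j-i|\left(1+\frac{i(i+j)}{A-i^2}\right)\le 2|j-i|.
\]
By \eqref{eq:convex}, every step $\vec g=\pm\vec g_j$ therefore satisfies $1\ge\phi_i(\vec g)+|\psi_i(\vec g)|/(4A)$. Summing along a shortest path gives
\[
\dist(o_p,\,o_{p'}+\Lambda\vec g_i)\ge\Lambda+\phi_i(o_{p'})-\phi_i(o_p)+\frac{|\psi_i(o_{p'}-o_p)|}{4A}.
\]
Hence the left side of item 3 is strictly greater than $\Lambda-1+|\psi_i(o_{p'}-o_p)|/(4A)$. It is an integer, so it is at least $\Lambda$. The other bound follows from $|\psi_i(o_{p'}-o_p)|\ge 2|p-p'|/A-1-C$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Inner Graph $G_I^t$}

Each layer $t\in[L]$ has its own inner graph $G_I^t$. It contains a copy of $G_B$ and the following parts.

\paragraph{Port nodes.} There is an \emph{input node} $u$ for each $t$-port $(d,Y)$, with $\pos(u)=Y$. There is an \emph{output node} $u$ for each $(t+1)$-port $(d,Y)$, with $\pos(u)=Y+f_{t+1}(d)$. The class of a port node is the class determined by $d$. The input and output nodes \emph{of a label $\ell$} are those of its ports at gaps $t$ and $t+1$. By Lemma \ref{lem:labels}, their positions are $Y_t(\ell)$ and $Y_t(\ell)+2v$. In particular, all positions lie in the box.

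\paragraph{Connectors.} For a label $\ell$ with class $i$ and velocity $v$, put $X=Y_t(\ell)+v$ and
\[
p=p_t(\ell)=2m^2(4W_1X_2+X_1)+mv_1+v_2\in[Q].
\]
The number $p$ determines $X$ and $v$, so distinct labels get distinct tracks $(i,p)$. We add two \emph{connectors}:
\begin{itemize}
\item one of length $3D+\sigma_i(p)+\|v\|^2$ from the input node of $\ell$ to $o_p$, and
\item one of length $3D-\sigma_i(p)+\|v\|^2$ from $o_p+\Lambda\vec g_i$ to the output node of $\ell$.
\end{itemize}
Both lengths lie in $[2D,5D]$. The two connectors and the track form the \emph{inner path} of $\ell$, which has length $\Lambda+6D+2\|v\|^2$. The connectors have $O(ZD)=O(Q\Lambda)$ nodes in total, so $G_I^t$ has $O(Q\Lambda)$ nodes.

\begin{lemma}[Inner Graph Distances]\label{lem:inner}
Let $\ell^*$ be a label with class $i^*$ and velocity $v^*$, and let $\Lambda^*=\Lambda+6D+2\|v^*\|^2$. Let $\pi$ be a simple path in $G_I^t$ from an input node $u$ to an output node $u'$, both of class $i^*$. Put $\delta=\pos(u')-\pos(u)-2v^*$. Then
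\[
|\pi|\ge\Lambda^*+2\ip{v^*}{\delta}+\|\delta\|_1.
\]
If $u$ and $u'$ are the port nodes of $\ell^*$ and $\pi$ is not the inner path of $\ell^*$, then $|\pi|\ge\Lambda^*+1$.
\end{lemma}
\begin{proof}
Suppose first that $\pi$ has a port node in its interior. Then it uses at least four connectors, and it crosses $G_B$ from the start of some track to the end of some track. By Lemma \ref{lem:base}(2), $|\pi|\ge 8D+\Lambda-D$. Since $|\delta_j|\le 2W_j$, \eqref{eq:scales} shows that $\Lambda^*+2\ip{v^*}\delta+\|\delta\|_1<\Lambda+7D$. Both claims follow.

Otherwise $\pi$ consists of the first connector of a label $\ell$, a path in $G_B$, and the second connector of a label $\ell'$. Both labels have class $i^*$. Let $v,X$ and $v',X'$ be their data as above, and let $E=X'-X$. We claim that
\begin{equation}\label{eq:hop}
\max\left\{0,\ \frac{|p_t(\ell)-p_t(\ell')|}{2A^2}-2\right\}\ge 4m\|E\|_1.
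\end{equation}
This is clear if $E=0$. If not, let $N=|4W_1E_2+E_1|$. As $|E_1|<W_1$, we have $N\ge|E_1|+m|E_2|\ge1$. Also $|p_t(\ell)-p_t(\ell')|\ge 2m^2N-m^2\ge m^2N$. So the left side of \eqref{eq:hop} is at least $8\kappa m^2N-2\ge4\kappa m^2N\ge4m\|E\|_1$.

By Lemma \ref{lem:base}(3) and \eqref{eq:hop},
\[
|\pi|\ge\Lambda+6D+\|v\|^2+\|v'\|^2+4m\|E\|_1.
\]
Now use $\delta=(v-v^*)+(v'-v^*)+E$ and $2\ip{v^*}{E}\le 2m\|E\|_1$. Expanding the two squares around $v^*$ gives
\[
|\pi|\ge\Lambda^*+2\ip{v^*}\delta+\|v-v^*\|^2+\|v'-v^*\|^2+2m\|E\|_1.
\]
The vectors are integral, so the last three terms sum to at least $\|\delta\|_1$. This proves the first claim.

For the second claim, note that $\delta=0$. If $|\pi|\le\Lambda^*$, the last display forces $v=v'=v^*$. Then $\ell$ and $\ell'$ have the same class, velocity, and position as $\ell^*$, so both equal $\ell^*$. By Lemma \ref{lem:base}(1), $\pi$ is the inner path of $\ell^*$.
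\end{proof}

\subsection{Composing the Final Graph $G$}

\paragraph{Outer weights.} For $a\in[Z]$ let $\theta(a)=\sum_{j=1}^a2^{\nu(j)+1}$. This is increasing, with $\theta(Z-1)=BZ$. For a gap $t$, let $S_t=2^{B-b_t}$, and for $d\in[2^{b_t}]$ let
\[
w_t(d)=\sum_{j=1}^d\left(\theta(jS_t)-2^{\nu(jS_t)}\right).
\]
Each summand is the midpoint of $\theta(jS_t-1)$ and $\theta(jS_t)$, and so lies in $[0,BZ]$. Also let $\bar v_t(d)$ be the velocity of the label with word $dS_t$, that is, the prefix $d$ padded with zeros.

\paragraph{Inner graph copies.} For each $(t,x,z)\in[L]\times[R]\times\zz_Z$, the graph $G$ contains a copy of $G_I^t$, which we call copy $(t,x,z)$.

\paragraph{Hubs.} The \emph{tag} of a $t$-port $(d,Y)$ is $Y$ if $\nu_t<h$, and is $Y_2$ otherwise. By Lemma \ref{lem:labels}(3), a $t$-port is determined by its prefix and its tag. For each gap $1\le t\le L-1$, each $(x,z)\in[R]\times\zz_Z$, and each tag $\tau$ of a $t$-port, we add a \emph{hub} $(t,x,z,\tau)$.

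A hub consists of a \emph{left} and a \emph{right} complete binary tree with a common root. Each tree has leaves $d\in[2^{b_t}]$, and its nodes are the dyadic intervals of leaves. An interval $I$ of size $2^r$ is joined to its parent $I'$ by a connection of length
\[
K2^r+\mu\big(w_t(\min I)-w_t(\min I')\big)\ \in\ [K2^r,\,2K2^r].
\]
Two facts follow. Leaf $d$ is at distance $K(2^{b_t}-1)+\mu w_t(d)$ from the root. Two leaves $d,d'$ of the same tree are at distance at least $K|d-d'|$: if their lowest common ancestor has size $2^{r+1}$, then $|d-d'|<2^{r+1}$, and the path between them uses two connections of length at least $K2^r$.

\paragraph{Attaching the hubs.} For each $t$-port $(d,Y)$ with tag $\tau$, hub $(t,x,z,\tau)$ receives the following two connections, each provided that the named copy exists:
\begin{itemize}
\item Left leaf $d$ is joined to the output node $u$ of this port in copy $(t-1,\,x-d,\,z-w_t(d))$, with length $2K-2\ip{\bar v_t(d)}{\pos(u)}$.
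\item Right leaf $d$ is joined to the input node $u$ of this port in copy $(t,\,x+d,\,z+w_t(d))$, with length $2K+2\ip{\bar v_t(d)}{\pos(u)}$.
\end{itemize}
We regard these connections as part of the hub. Their lengths lie in $[K,3K]$. Each leaf and each port node meets at most one of them. This completes $G$.

\paragraph{Critical paths.} There is one critical path for each label $\ell$ and each $(x_0,z_0)\in[R/2]\times\zz_Z$. For $t=0,\dots,L-1$ it follows the inner path of $\ell$ in copy $(t,x_t,z_t)$, where
\[
x_t=x_{t-1}+2d_t(\ell),\qquad z_t=z_{t-1}+2w_t(d_t(\ell)).
\]
Between consecutive copies it crosses a hub, from left leaf $d_t(\ell)$ to right leaf $d_t(\ell)$. All these copies and hubs exist: we have $2^{b_t}\le Cm2^{\nu_t}$, so \eqref{eq:levels} gives $x_t-x_0\le 10ChmL=R/2$.

\begin{lemma}[Properties of Final Graph $G$]\label{lem:final}~
\begin{enumerate}
\item $G$ has $O(h^5m^{30}/C^3)$ nodes.
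\item Each critical path contains $L$ tracks. The tracks of all critical paths are pairwise edge-disjoint, and together they have at least $h^3m^{30}/C^2$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}~
\begin{enumerate}
\item The copies have $O(LRZ\cdot Q\Lambda)$ nodes in total, and $Q\Lambda=\Theta(h^4m^{10}/C^5)$. A hub in gap $t$ has $O(KB2^{b_t})$ nodes. In both cases of the definition of a tag, the number of tags times $2^{b_t}$ is at most $CW_1W_22^{\nu_t}$. By \eqref{eq:levels} and $B=O(h)$, the hubs therefore have
\[
O\big(LRZ\cdot hKBCW_1W_2\big)=O\big(LRZ\cdot h^6m^{10}/C^6\big)
\]
nodes. This is $O(LRZ\cdot Q\Lambda)$, since $h^2\le C$. Finally, $LRZ=20C^2hm^{20}$.
\item A track in a given copy determines the label, and the label and the copy determine $(x_0,z_0)$. So no track is used twice, and Lemma \ref{lem:base}(1) gives disjointness. There are $RZ^2/2$ critical paths, and their tracks have $RZ^2L\Lambda/2=2560h^3m^{30}/C^2$ edges.\qedhere
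\end{enumerate}
\end{proof}

\section{Analysis Framework}

Fix a critical path $\pi^*$ from $s$ to $s'$. Let $\ell^*$ be its label, with class $i^*$, velocity $v^*$, word $a^*$, and prefixes $d_t^*$. Put $\theta^*=\theta(a^*)$, so that $0\le\mu\theta^*\le K$. Let $\pi$ be any simple path from $s$ to $s'$ in $G$.

\begin{definition}[Moves]
The path $\pi$ splits at port nodes into \emph{inner moves}, which are its maximal subpaths within one inner graph copy, and \emph{outer moves}, each of which runs through one hub. An inner move is \emph{forward} if it goes from an input node to an output node. An outer move is \emph{forward} if it goes from an output node to an input node.
\end{definition}

A port node has at most one edge leaving its copy, and $s$ and $s'$ have none. So the two kinds of moves alternate, and the first and last moves are inner moves.

For a port node $u$ in copy $(t,x,z)$, write $x(u)=x$. Let $u^*$ be the port node of $\pi^*$ that lies in the same layer as $u$ and is of the same kind (input or output).

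\begin{definition}[Offset, Potential, and Excess]
The \emph{offset} of $u$ is $\xi(u)=\pos(u)-\pos(u^*)$. The \emph{potential} of $u$ is
\[
\Phi(u)=\big|\pi^*[s,u^*]\big|+\mu\theta^*\big(x(u)-x(u^*)\big)+2\ip{v^*}{\xi(u)}.
\]
The \emph{excess} of a move $M$ from $u$ to $u'$ is $\Delta(M)=|M|-\big(\Phi(u')-\Phi(u)\big)$.
\end{definition}

Since $\Phi(s)=0$ and $\Phi(s')=|\pi^*|$, the potentials telescope:
\begin{equation}\label{eq:telescope}
|\pi|-|\pi^*|=\sum_M\Delta(M).
\end{equation}

We call an inner move \emph{regular} if it is forward and both its ends have class $i^*$.

\begin{lemma}[Inner Moves]\label{lem:innermove}
Every inner move has $\Delta(M)\ge-2\Lambda$. A regular move from $u$ to $u'$ has $\Delta(M)\ge\|\xi(u')-\xi(u)\|_1$.
\end{lemma}
\begin{proof}
Within one copy, $\Phi$ varies by at most $\Lambda^*+D/5\le2\Lambda$, by \eqref{eq:scales} and \eqref{eq:small}. For a regular move, the vector $\delta$ of Lemma \ref{lem:inner} equals $\xi(u')-\xi(u)$, and $\Phi(u')-\Phi(u)=\Lambda^*+2\ip{v^*}\delta$. Now apply that lemma.
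\end{proof}

\section{Completing the Analysis}

\subsection{Lower Bounding the Excess of Outer Moves}

For a gap $t$ and $d\in[2^{b_t}]$, define the integer
\[
\rho_t(d)=w_t(d)-w_t(d_t^*)-\theta^*(d-d_t^*).
\]
We have $\rho_t(d_t^*)=0$. Any other prefix is penalized according to how early it departs from $a^*$.

\begin{lemma}[Convexity]\label{lem:rho}
Let $d\ne d_t^*$, and let $e$ be the highest bit at which the words $dS_t$ and $a^*$ differ. Then $\rho_t(d)\ge2^e$.
\end{lemma}
\begin{proof}
Note that $2^e\ge S_t$, because the words differ within their first $b_t$ bits. Suppose $d>d_t^*$. For $d_t^*<j\le d$ we have $a^*\le jS_t-1$, so
\[
\rho_t(d)=\sum_{j=d_t^*+1}^{d}\left(\theta(jS_t-1)+2^{\nu(jS_t)}-\theta^*\right)\ge\sum_{j=d_t^*+1}^{d}2^{\nu(jS_t)}.
\]
Clearing the bits of $dS_t$ below bit $e$ produces one of the numbers $jS_t$ in this sum, and its term is $2^e$.

If $d<d_t^*$, then $a^*\ge jS_t$ for $d<j\le d_t^*$, so
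\[
\rho_t(d)=\sum_{j=d+1}^{d_t^*}\left(\theta^*-\theta(jS_t)+2^{\nu(jS_t)}\right)\ge\sum_{j=d+1}^{d_t^*}2^{\nu(jS_t)}.
\]
Now clearing the bits of $a^*$ below bit $e$ produces a term equal to $2^e$.
\end{proof}

\begin{lemma}[Forward Outer Moves]\label{lem:forward}
Let $M$ be a forward outer move in gap $t$ from $u$ to $u'$, through left leaf $d$ and right leaf $d'$.
\begin{enumerate}
\item If $d=d'=d_t^*$, then $\Delta(M)=0$ and $\xi(u)=\xi(u')$.
\item In all cases, $\Delta(M)\ge\frac\mu2\big(\rho_t(d)+\rho_t(d')\big)$.
\item If $u$ or $u'$ has a class other than $i^*$, then $\Delta(M)\ge8\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P,P'$ be the positions of $u,u'$, and let $P_*,P_*'$ be the positions of the corresponding port nodes of $\pi^*$. By construction, $x(u')-x(u)=d+d'$ and
\[
|M|=2K(2^{b_t}+1)+\mu\big(w_t(d)+w_t(d')\big)-2\ip{\bar v_t(d)}{P}+2\ip{\bar v_t(d')}{P'}.
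\]
The same formulas hold for the move of $\pi^*$ in gap $t$, with both prefixes equal to $d_t^*$. Substituting into the definition of excess gives $\Delta(M)=\mu\big(\rho_t(d)+\rho_t(d')\big)+F$, where
\[
F=2\ip{v^*-\bar v_t(d)}{P}-2\ip{v^*-\bar v_t(d')}{P'}-2\ip{v^*-\bar v_t(d_t^*)}{P_*-P_*'}.
\]

Suppose $d=d'=d_t^*$. Then $u$ and $u'$ have the same prefix and the same tag, so they belong to the same $t$-port. Hence $P-P'=f_t(d_t^*)=P_*-P_*'$. This gives $F=0$ and item 1.

Otherwise, let $e$ be the highest bit at which $dS_t$ or $d'S_t$ differs from $a^*$. This bit lies within the prefix, so the three words $dS_t$, $d'S_t$, $d_t^*S_t$ all agree with $a^*$ above bit $e$. Each of the three terms of $F$ has absolute value at most
\[
2\lambda_1W_1|v_1^*-\bar v_1|+2\lambda_2W_2|v_2^*-\bar v_2|,
\]
where $\bar v$ is the velocity of one of these words. We bound this in three cases.
\begin{itemize}
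\item If $e<2h$, then $\bar v=v^*$ and the expression is $0$.
\item If $2h\le e<3h$, then $\bar v_1=v_1^*$ and $|v_2^*-\bar v_2|<2^{e+1}/m^2$.
\item If $e\ge3h$, then both differences are less than $m\le2^e/m^2$.
\end{itemize}
In every case the expression is at most $4\lambda_2W_22^e/m^2=16\kappa hm^22^e$. Thus $|F|\le48\kappa hm^22^e=\frac\mu22^e$. Lemma \ref{lem:rho} gives $\rho_t(d)+\rho_t(d')\ge2^e$, and item 2 follows. If a class is wrong, then $e\ge5h$, and so $\Delta(M)\ge\mu m^5/2\ge8\Lambda$ by \eqref{eq:scales}.
\end{proof}

\begin{lemma}[Other Outer Moves]\label{lem:other}
An outer move $M$ that is not forward has $\Delta(M)\ge K$.
\end{lemma}
\begin{proof}
Suppose $M$ joins two input nodes or two output nodes. Then it uses two leaves $d,d'$ of the same tree, so $|M|\ge2K+K|d-d'|$. The potential changes by at most $\mu\theta^*|d-d'|+D/5\le K|d-d'|+K$.

In the remaining case, $M$ goes from an input node $u'$ in some layer $t$ back to an output node $u$ in layer $t-1$. The move of $\pi^*$ in gap $t$ has length at least $2K2^{b_t}$, and $x(u')\ge x(u)$. Hence
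\[
\Phi(u')-\Phi(u)\ge 2K2^{b_t}-2Kd_t^*-D/5\ge0,
\]
and so $\Delta(M)\ge|M|\ge K$.
\end{proof}

\subsection{Paths That Leave the Outer Route}

We say that $\pi$ \emph{follows the outer route} if each of its outer moves is forward and uses the two leaves numbered $d_t^*$, where $t$ is the gap of that move.

\begin{lemma}\label{lem:leave}
If $\pi$ does not follow the outer route, then $|\pi|-|\pi^*|\ge\mu Z/4$.
\end{lemma}
\begin{proof}
Call an outer move \emph{heavy} if it is not forward or has an end of class other than $i^*$. By Lemmas \ref{lem:forward} and \ref{lem:other}, every outer move has nonnegative excess, and heavy moves have excess at least $8\Lambda$.

Every inner move that is not regular is adjacent in $\pi$ to a heavy move. Indeed, it starts at an output node, or ends at an input node, or has an end of the wrong class. That node is neither $s$ nor $s'$, and the outer move which shares it is heavy. A heavy move is adjacent to two inner moves, and by Lemma \ref{lem:innermove} these have total excess at least $-4\Lambda$. Regular moves have nonnegative excess. So \eqref{eq:telescope} gives
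\[
|\pi|-|\pi^*|\ge\frac12\sum_{M\text{ outer}}\Delta(M).
\]

If some outer move is not forward, the right side is at least $K/2\ge\mu Z/4$. Otherwise $\pi$ makes exactly one outer move in each gap $1\le t\le L-1$, say through leaves $d_t$ and $d_t'$. Since $\pi$ and $\pi^*$ begin in the same copy and end in the same copy,
\[
\sum_t(d_t+d_t'-2d_t^*)=0\qquad\text{and}\qquad\sum_t\big(w_t(d_t)+w_t(d_t')-2w_t(d_t^*)\big)\equiv0\pmod Z.
\]
Therefore $\sum_t\big(\rho_t(d_t)+\rho_t(d_t')\big)$ is a multiple of $Z$. Some leaf differs from $d_t^*$, so by Lemma \ref{lem:rho} this sum is positive, and hence it is at least $Z$. Lemma \ref{lem:forward}(2) finishes the proof.
\end{proof}

\subsection{Paths That Follow the Outer Route}

Such a path can still avoid the tracks of $\pi^*$, by borrowing those of other labels that travel with $\ell^*$. The next lemma shows that it pays for doing so in proportion to the number of layers involved.

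\begin{lemma}\label{lem:follow}
Suppose $\pi$ follows the outer route and omits at least one edge from each of $N$ tracks of $\pi^*$. Then $|\pi|-|\pi^*|\ge\kappa N/2$.
\end{lemma}
\begin{proof}
The path $\pi$ visits the same copies as $\pi^*$ and makes one regular inner move $M_t$ in each layer $t$. Its outer moves have excess $0$. At gap $t$ it uses a $t$-port $(d_t^*,\,Y_t(\ell^*)+\xi_t)$, where $\xi_t$ is the offset of its port nodes at that gap, and $\xi_0=\xi_L=0$. By Lemma \ref{lem:innermove},
\[
\Delta(M_t)\ge\|\xi_{t+1}-\xi_t\|_1.
\]
Let $J=\{t:\xi_t\ne0\}$. We claim that
\begin{equation}\label{eq:variation}
\sum_{t\in[L]}\|\xi_{t+1}-\xi_t\|_1\ge\kappa|J|.
\end{equation}
We treat the two coordinates separately, using Lemma \ref{lem:labels}(3). A \emph{run} is a maximal interval of gaps on which the given coordinate of $\xi_t$ is nonzero. The coordinate rises from $0$ and returns to $0$ around each run, so it suffices to show that a run of $g$ gaps contributes at least $\kappa g$ to \eqref{eq:variation}.

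The first coordinate vanishes whenever $m\mid t$. So its runs have $g<m$, and each contributes at least $\lambda_1=\kappa m$.

For the second coordinate, a run with $g<m^2$ contributes at least $\lambda_2=\kappa m^2$. For a longer run, choose $r\ge0$ with $m^22^r\le g<m^22^{r+1}$. The run contains a multiple $t$ of $m^22^r$. It contains no multiple of $m^4$, so $r<2h$. The second coordinate of $\xi_t$ is then a nonzero multiple of $2^r$. Hence the run contributes at least $2\cdot2^r\lambda_2>\kappa g$. This proves \eqref{eq:variation}.

At most $2|J|$ layers border a gap in $J$. In any other layer, $M_t$ joins the two port nodes of $\pi^*$, and the term of \eqref{eq:variation} for that layer is $0$. If $M_t$ omits an edge of the track of $\pi^*$ there, then $\Delta(M_t)\ge1$ by Lemma \ref{lem:inner}. So by \eqref{eq:telescope},
\[
|\pi|-|\pi^*|\ge\kappa|J|+\max\{0,\,N-2|J|\}\ge\kappa N/2.\qedhere
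\]
\end{proof}

\subsection{Finishing the Lower Bound}

\begin{lemma}\label{lem:error}
Every spanner $H$ of $G$ with at most $h^3m^{30}/(2C^2)$ edges has additive error at least $m^7/(64C^8)$.
\end{lemma}
\begin{proof}
The tracks on critical paths are edge-disjoint and of equal length. By Lemma \ref{lem:final}(2), $H$ contains at most half of them in full. So there is a critical path $\pi^*$, say from $s$ to $s'$, such that at least $L/2$ of its tracks are missing an edge in $H$. By Lemmas \ref{lem:leave} and \ref{lem:follow}, every simple path from $s$ to $s'$ in $H$ has length at least
\[
|\pi^*|+\min\{\mu Z/4,\ \kappa L/4\}=|\pi^*|+\frac{m^7}{64C^8}.
\]
Since $\dist_G(s,s')\le|\pi^*|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:final}(1), there is an absolute constant $\alpha\ge1$ such that $G$ has at most $\alpha h^5m^{30}/C^3$ nodes. Given $n$ and $c$, let $C$ be the least power of two with $C\ge2^{36}\alpha c\log^2n$. Let $h$ be the largest integer with $\alpha h^52^{30h}/C^3\le n$, and put $m=2^h$. By maximality,
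\begin{equation}\label{eq:n}
n\le2^{35}\alpha h^5m^{30}/C^3.
\end{equation}
For large $n$ we have $8\le h\le\log n$, so $64\le h^2\le C$. Then $h^5\le C^3$, and \eqref{eq:n} gives $m=\Omega(n^{1/30})$. Since $c\le n^{1/400}$, we also have $C^{12}\le m$ for large $n$. The construction therefore applies.

Build $G$ and add isolated nodes until it has exactly $n$ nodes. By \eqref{eq:n} and the choice of $C$, we have $cn\le h^3m^{30}/(2C^2)$. By Lemma \ref{lem:error}, every spanner with at most $cn$ edges has additive error at least
\[
\frac{m^7}{64C^8}=\Omega\left(\frac{n^{7/30}}{c^8\log^{16}n}\right).\qedhere
\]
\end{proof}

\end{document}
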